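# Non-autonomous Hamiltonian diffeomorphisms and the generic Conley conjecture on semipositive manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $C^\infty$-generic Conley conjecture for all closed semipositive symplectic manifolds. These include all monotone manifolds and all closed symplectic manifolds of dimension at most six. It follows that on these manifolds the non-autonomous Hamiltonian diffeomorphisms contain a Hofer-open, $C^\infty$-dense set. We also show, with no genericity assumption, that a Hamiltonian diffeomorphism of a monotone manifold with finitely many periodic points has a non-hyperbolic one.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n>0$ and minimal Chern number $N$. Let $\mathrm{Aut}\subset\mathrm{Ham}$ be the set of time-one maps of time-independent Hamiltonians. Put
$$W=\mathrm{Ham}\setminus\overline{\mathrm{Aut}},$$
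where the closure is taken in Hofer's metric. This is the largest Hofer-open set with no autonomous element.

### Previous results

Polterovich and Shelukhin [PS, Theorem 1.4] proved that $W$ is $C^\infty$-dense when $M$ is symplectically aspherical. Sugimoto [Su1, Theorem 1.2] proved that $W$ is Hofer-dense and $C^0$-dense for every closed $M$. He obtained $C^\infty$-density of $W$ only for convex manifolds.

The difficulty in the closed case is to create a non-fixed periodic point by a $C^\infty$-small perturbation. This leads to the *generic Conley conjecture*: a $C^\infty$-generic Hamiltonian diffeomorphism has infinitely many periodic points. Wherever the conjecture holds, the method of [PS, Su1] gives $C^\infty$-density of $W$, so we regard those cases as known. The best previous results establish it under any one of the following hypotheses.

* $H^{\rm odd}(M;\mathbb Q)\neq0$, or $n$ is odd, or $N>1$ (Ginzburg–Gürel [GG1, GG3], Sugimoto [Su2]).
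* $H^*(M;\mathbb Z)$ has torsion (Bai–Shelukhin–Wilkins–Xu [BSWX]).
* For some prime $p$, a mod $p$ class of degree greater than $n$ has no higher classical Steenrod terms and an undeformed quantum Steenrod power [BSWX, Corollary 1.7]. This covers manifolds that are not geometrically uniruled, the monotone cubic surface $X$, and monotone $X\times X\times\mathbb{CP}^2$.

None of these criteria applies even to the one-point blow-up of $\mathbb{CP}^2$.

### New results

We call $M$ *monotone* if $\omega=\lambda c_1$ on $\pi_2(M)$ for some $\lambda>0$. It is *semipositive* if no $A\in\pi_2(M)$ has $\omega(A)>0$ and $3-n\le c_1(A)<0$. Monotone manifolds and all manifolds of dimension at most six are semipositive.

**Theorem A.** *If $M$ is semipositive, then $W$ is $C^\infty$-dense in $\mathrm{Ham}$. For every closed $M$, it is $C^1$-dense. Both density statements remain true if the $C^0$-closure of $\mathrm{Aut}$ is also removed from $W$.*

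Let $\mathcal G_d$ be the set of $\phi\in\mathrm{Ham}$ having a point of some minimal period $k\ge d$ that is a nondegenerate fixed point of $\phi^k$. This set is $C^1$-open. As in [BSWX], periodic points need not be contractible.

**Theorem B.** *If $M$ is semipositive, then every $\mathcal G_d$ is $C^\infty$-dense. In particular, the generic Conley conjecture holds for $M$.*

**Theorem C.** *If $M$ is monotone, every Hamiltonian diffeomorphism with finitely many periodic points has a non-hyperbolic periodic point.*

Theorem C was known under additional hypotheses on the topology, the quantum product or the quantum Steenrod operations [GG2, Su2, BSWX]. We do not prove $C^\infty$-density on all closed manifolds. Section 9 states what our method gives beyond the semipositive case.

### Method

Call $\phi\in\mathrm{Ham}$ a *hyperbolic pseudo-rotation* if it has finitely many periodic points and all are hyperbolic. As in [GG1, Su2], the problem is to exclude an open set of such maps. We prove two restrictions on quantum cohomology.

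1. On a monotone manifold, one hyperbolic pseudo-rotation forces quantum cohomology in positive characteristic to have no nonzero nilpotents (Section 4).
2. An open set of them forces all eigenvalues of quantum multiplication to lie in the ground field (Section 5).

Section 6 derives contradictions from these restrictions. The idea of exploiting hyperbolicity through the leading term of the equivariant pair-of-pants product appears in [BSWX]. Independent perturbation of actions is used in [GG1].

## 2. Floer theory

In Sections 2–6, $M$ is semipositive. Let $\mathcal H=C^\infty(S^1\times M)$. For $H\in\mathcal H$, let $\phi_H$ be its time-one map and put $H^{(k)}(t,x)=kH(kt,x)$. Write $\mathrm{Fix}_c(\phi_H^k)$ for the set of fixed points whose $H^{(k)}$-orbits are contractible.

For a field $\mathbb F$, let
$$\Lambda=\Big\{\sum a_iT^{\lambda_i}: a_i\in\mathbb F,\ \lambda_i\in\mathbb R,\ \lambda_i\to+\infty\Big\}.$$
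This field is complete for the non-archimedean norm with $|T^\lambda|=e^{-\lambda}$. Put $\Lambda_0=\{|z|\le1\}$ and $\Lambda_+=\{|z|<1\}$. The norm of a matrix is the maximum norm of its entries.

Fix a homomorphism $\chi:H_2(M;\mathbb Z)\to\mathbb F^\times$. Let $QH=H^*(M;\Lambda)$ carry the quantum product in which spheres of class $A$ have weight $\chi(A)T^{\omega(A)}$.

Suppose the contractible one-periodic orbits of $H$ are nondegenerate. The Floer cochain complex $CF(H)$ is the free $\Lambda_0$-module on these orbits. Cylinders are weighted by $T^{\text{energy}}$ and twisted by $\chi$ using fixed cappings. An orbit has degree $n+\mu$ modulo $2N$, where $\mu$ is the Conley–Zehnder index.

We use the following standard facts. See [HS] and [MS, Chapter 12], and [Va] for the formulation over $\Lambda_0$.

**(F1)** The PSS map is a graded isomorphism $QH\to H^*(CF(H)\otimes\Lambda)$. Each $a\in H^*(M;\mathbb F)$ acts $\Lambda_0$-linearly on $H^*(CF(H))$ by the cap product. Under PSS this action is $a*$.

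**(F2)** If $H\le G$, a monotone homotopy $H_s$ defines a continuation map $CF(H)\to CF(G)$. The exponent of $T$ attached to a solution $v$ is
$$\iint\big(|\partial_sv|^2+(\partial_sH_s)(t,v)\big)\,ds\,dt\ \ge 0.$$
On cohomology these maps are independent of the homotopy, respect composition, and commute with cap products. For a constant $c\ge0$, the map $CF(H)\to CF(H+c)=CF(H)$ is multiplication by $T^c$.

## 3. Index restrictions

The following lemma is essentially contained in [GG1, Su2, BSWX].

**Lemma 3.1.** *Let $\phi=\phi_H$ be a hyperbolic pseudo-rotation. Then $n$ is even, $N=1$, and $H^*(M;\mathbb Z)$ is free and concentrated in even degrees. Let $m$ be its rank. For every $k\ge1$, the set $\mathrm{Fix}_c(\phi^k)$ equals $\mathrm{Fix}_c(\phi)$ and has $m$ elements, and the differential of $CF(H^{(k)})$ vanishes.*

*Proof.* Choose $k_0$ maximizing $\#\mathrm{Fix}_c(\phi^{k_0})$. Every contractible orbit of $H^{(lk_0)}$ is then the $l$-th iterate of a contractible orbit of $H^{(k_0)}$. A capped hyperbolic orbit satisfies $\mu(\bar x^l)=l\mu(\bar x)$.

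For even $l$, all indices are therefore even and the differential vanishes. By (F1), $H^j(M;\mathbb F)=0$ unless $j\equiv n\pmod2$. Taking $j=0$ shows that $n$ is even. Since $\mathbb F$ is arbitrary, integral cohomology is free and even.

Suppose an integer $e\ge2$ divides all spherical Chern numbers. For $l=2e$, all indices are divisible by $2e$. This contradicts (F1), since $H^0$ and $H^2$ are both nonzero. Hence $N=1$.

Finally, (F1) gives
$$m\le\#\mathrm{Fix}_c(\phi)\le\#\mathrm{Fix}_c(\phi^k)\le\#\mathrm{Fix}_c(\phi^{2kk_0})=m.$$
Thus $CF(H^{(k)})$ has the same rank as its cohomology, so its differential is zero. ∎

## 4. Hyperbolicity excludes nilpotents

In this section $M$ is monotone and $\phi_H$ is a hyperbolic pseudo-rotation with contractible orbits $x_1,\dots,x_m$. Take $\mathbb F=\mathbb F_p$ and $\chi=1$.

Let $u$ generate $H^2(B\mathbb Z/p;\mathbb F_p)$. For $p=2$ it is the square of the degree-one generator. All classes and orbits have even degree by Lemma 3.1, so we need only the even part of the equivariant theory. Let $\mathcal R$ be the ring of series $\sum_{j\ge0}c_ju^j$, $c_j\in\Lambda$, for which the norm $\sup_j|c_j|$ is finite.

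We use three known results, stated here in our situation.

**(S1) The equivariant PSS isomorphism.** The $\mathbb Z/p$-equivariant Floer cohomology of $H^{(p)}$ is isomorphic to $QH\,\widehat\otimes\, H^*(B\mathbb Z/p)$. There are exactly $m$ orbits, so the equivariant differential vanishes by comparison of ranks. The usual energy estimate bounds the loss of action under the PSS map and its inverse, uniformly in the power of $u$. We therefore have an $\mathcal R$-linear isomorphism
$$\Psi:QH\otimes_\Lambda\mathcal R\longrightarrow\bigoplus_i\mathcal R\,x_i^p ,$$
where $x_i^p$ is the $p$-th iterate of $x_i$.

**(S2) The equivariant pair-of-pants product.** There is an additive power map $\mathcal P:CF(H)\to\bigoplus_i\Lambda_0[[u]]\,x_i^p$ with $\mathcal P(zx)=z^p\mathcal P(x)$. After extension to $\Lambda$, it satisfies
$$\mathcal P\circ\mathrm{PSS}=\Psi\circ QSt,$$
where $QSt$ is the quantum Steenrod operation. Modulo $\Lambda_+$,
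$$\mathcal P(x_i)\equiv c_i\,u^{\nu_i}x_i^p,\qquad c_i\in\mathbb F_p^\times,\qquad 2\nu_i=(p-1)n+p\mu(\bar x_i)-\mu(\bar x_i^p).$$

**(S3) The operators of Seidel and Wilkins.** For $a\in QH$ there is an $\mathcal R$-linear endomorphism $Q\Sigma_a$ of $QH\otimes\mathcal R$ such that
$$Q\Sigma_a(1)=QSt(a),\qquad Q\Sigma_aQ\Sigma_b=Q\Sigma_{a*b},\qquad Q\Sigma_a|_{u=0}=a^{*p}*{}.$$

Statement (S3) is in [SW, Section 1]. For $p=2$, statements (S1) and (S2) are due to Seidel [Se, in particular Proposition 6.7] and Wilkins [Wi]. They are collected for closed monotone manifolds in [CGG, Section 3]. For odd $p$, see [SZ] and [BX], and [BSWX, Appendix A] for the comparison of definitions. We need (S1)–(S3) at odd primes only for Theorem C.

**Proposition 4.1.** *The algebra $QH$ has no nonzero nilpotent element.*

*Proof.* By hyperbolicity, every $\nu_i$ equals $\nu=(p-1)n/2$. Let $P$ be the matrix with columns $\mathcal P(x_i)$. Write
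$$P=P_0+u^\nu U,$$
where $P_0$ is a polynomial in $u$ of degree less than $\nu$. By (S2), the finitely many coefficients of $P_0$ lie in $\Lambda_+$, so $\varepsilon:=\|P_0\|<1$. The matrix $U$ is invertible modulo $(u,\Lambda_+)$, so $U\in GL_m(\Lambda_0[[u]])$. In particular, multiplication by $U^{\pm1}$ preserves norms.

If there is a nonzero nilpotent, there is an $a\ne0$ with $a*a=0$. Let $X\neq0$ be the matrix of $a*$ in the basis $\mathrm{PSS}^{-1}(x_i)$. Rescale $a$ so that $\|X\|=1$. Let $Y$ be obtained by raising each entry of $X$ to the $p$-th power. Then $\|Y\|=1$, and $Y$ does not depend on $u$.

Let $S$ be the matrix of $\Psi\, Q\Sigma_a\Psi^{-1}$. By (S1) and (S3), its norm is finite and $S|_{u=0}=0$. The identity $Q\Sigma_a(QSt(b))=QSt(a*b)$ and (S2) give $SP=PY$. Equivalently,
$$u^\nu(SU-UY)=P_0Y-SP_0 .$$
Put $B=UYU^{-1}$, so that $\|B\|=1$. Multiplication by $u$ preserves the norm, and hence
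$$\|S-B\|\le\varepsilon\max(1,\|S\|).$$
If $\|S\|>1$, the left side equals $\|S\|$, which is impossible. Thus $\|S-B\|\le\varepsilon$. Setting $u=0$ gives
$$1=\|U(0)\,Y\,U(0)^{-1}\|\le\varepsilon<1,$$
a contradiction. ∎

## 5. Robustness forces the eigenvalues into the ground field

Call a hyperbolic pseudo-rotation $\phi_H$ *robust* if $\phi_G$ is a hyperbolic pseudo-rotation for every $G$ in a neighbourhood of $H$ in $\mathcal H$.

**Proposition 5.1.** *Suppose $M$ has a robust hyperbolic pseudo-rotation. Then for every $\mathbb F$, every $\chi$ and every $a\in H^*(M;\mathbb F)$, all eigenvalues of $a*:QH\to QH$ lie in $\Lambda$.*

*Proof.* Let $\phi_H$ be robust, with contractible orbits $x_1,\dots,x_m$. Their graphs in $S^1\times M$ are disjoint. Choose $f_i:S^1\times M\to[0,1]$ equal to $1$ near the graph of $x_i$ and to $0$ near the other graphs. Fix $\delta>0$ so small that every $H_i=H+\delta f_i$ generates a hyperbolic pseudo-rotation.

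Each $x_j$ is still an orbit of $H_i$. By Lemma 3.1, for every $k$ the contractible orbits of $H_i^{(k)}$ are exactly $x_1^k,\dots,x_m^k$, and all Floer differentials vanish.

Fix $k$, and put $C=CF(H^{(k)})$ and $C_i=CF(H_i^{(k)})$. The inequalities $H\le H_i\le H+\delta$ give continuation maps
$$C\xrightarrow{\ \alpha_i\ }C_i\xrightarrow{\ \beta_i\ }C,\qquad \beta_i\alpha_i=T^{k\delta}.$$
Use linear homotopies to define them. By (F2), the solutions with exponent zero are the constant cylinders over those orbits along which the Hamiltonian does not change. These cylinders are regular. Hence, modulo $\Lambda_+$,
$$\alpha_i(x_j^k)\equiv x_j^k\quad(j\ne i),\qquad y_i:=\beta_i(x_i^k)\equiv x_i^k .$$

It follows that $y_1,\dots,y_m$ is a basis of $C$. Likewise, $x_i^k$ and the vectors $\alpha_i(x_j^k)$, $j\neq i$, form a basis of $C_i$. Applying $\beta_i$ to the latter basis gives
$$\beta_i(C_i)\subset\Lambda_0y_i+T^{k\delta}C .$$
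Since $\beta_i$ commutes with cap products,
$$a\cdot y_i=\beta_i(a\cdot x_i^k)\in\Lambda_0y_i+T^{k\delta}C .$$
So $a$ acts diagonally modulo $T^{k\delta}$ in the basis $(y_i)$.

By (F1), the characteristic polynomial $Q$ of this action is that of $a*$ on $QH$. In particular it is independent of $k$. We have shown that for every $k$ there are $z_{i,k}\in\Lambda_0$ with
$$Q(z)\equiv\prod_{i=1}^m(z-z_{i,k})\pmod{T^{k\delta}}.$$

Let $z$ be a root of $Q$ in a finite extension of $\Lambda$, equipped with the extended norm. Then $|z|\le1$, so $\prod_i|z-z_{i,k}|\le e^{-k\delta}$. Thus $\operatorname{dist}(z,\Lambda)\le e^{-k\delta/m}$ for every $k$. Since $\Lambda$ is complete, $z\in\Lambda$. ∎

## 6. Non-existence

**Theorem 6.1.** *A closed semipositive manifold has no robust hyperbolic pseudo-rotation.*

### 6.1. Monotone manifolds, and the proof of Theorem C

Suppose $M$ is monotone and has a hyperbolic pseudo-rotation. Let $\mathcal A$ be $H^*(M;\mathbb Z)$ with the quantum product $\circ$ in which every sphere has weight $1$. The sums are finite by monotonicity. By Lemma 3.1, $\mathcal A$ is a commutative ring, free of rank $m$ over $\mathbb Z$.

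For $\chi=1$, the map $b\mapsto T^{-\lambda\deg(b)/2}b$ on homogeneous classes defines an algebra isomorphism
$$\mathcal A\otimes\Lambda\cong QH. \tag{1}$$
Let $\mathrm{pt}\in H^{2n}(M)$ be the point class. The fundamental class axiom gives $\int_M a\circ b=\int_M a\cup b$. Thus $\int_M\mathrm{pt}\circ\mathrm{pt}=0$, whereas $\int_M\mathrm{pt}=1$. Consequently
$$\mathrm{pt}\circ\mathrm{pt}\ne\mathrm{pt}\quad\text{in }\mathcal A/2\mathcal A. \tag{2}$$

*Proof of Theorem 6.1 for monotone $M$.* Take $\mathbb F=\mathbb F_2$. By Proposition 5.1 and (1), the eigenvalues of $\mathrm{pt}\,\circ$ on $\mathcal A/2\mathcal A$ lie in $\Lambda$. They are algebraic over $\mathbb F_2$, which is algebraically closed in $\Lambda$, so they are $0$ or $1$. Hence $\mathrm{pt}\circ\mathrm{pt}-\mathrm{pt}$ is nilpotent. It vanishes by Proposition 4.1, contradicting (2). ∎

*Proof of Theorem C.* Suppose there is a hyperbolic pseudo-rotation, not necessarily robust. By Proposition 4.1 and (1), the ring $\mathcal A/p\mathcal A$ is reduced for every prime $p$. It is therefore a product of finite fields, and its trace form is nondegenerate. So no prime divides the discriminant of $\mathcal A$, which must be $\pm1$.

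It follows that $\mathcal A\otimes\mathbb Q$ is a product of number fields $K_j$. If $\mathcal O$ is the product of their rings of integers, then
$$\pm1=\operatorname{disc}\mathcal A=[\mathcal O:\mathcal A]^2\prod_j\operatorname{disc}K_j .$$
By Minkowski's theorem, $\mathbb Q$ is the only number field of discriminant $\pm1$. Hence $\mathcal A\cong\mathbb Z^m$ as a ring. Every element of $\mathcal A/2\mathcal A\cong\mathbb F_2^m$ is then idempotent, contradicting (2). ∎

### 6.2. Blow-ups of the projective plane

Let $M$ be a symplectic blow-up of $\mathbb{CP}^2$ at $r\ge1$ points, with arbitrary sizes. Take $\mathbb F=\mathbb Q$. We will find $\chi$ and $b\in H^2(M)$ such that $\operatorname{tr}((b*)^2)$ has negative lowest-order coefficient. A sum of squares in $\Lambda$ cannot have this property. So $b*$ has an eigenvalue outside $\Lambda$, and Proposition 5.1 proves Theorem 6.1 for $M$.

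**Setup.** Identify $H_2$ with $H^2$. We may choose a standard basis $L,E_1,\dots,E_r$ in which $\omega$ is reduced [KK]:
$$c_1=3L-\sum E_j,\qquad[\omega]=\ell L-\sum e_jE_j,\qquad e_1\ge\dots\ge e_r>0,$$
with $\ell\ge e_1+e_2+e_3$ if $r\ge3$. Put
$$F=L-E_1,\qquad\tau=\tfrac12\omega(F)=\tfrac12(\ell-e_1).$$

For $c_1(A)\geq 1$, let $\mathrm{GW}(A)$ be the genus-zero invariant counting spheres of class $A$ through $c_1(A)-1$ points. It equals $1$ for $F$, for each $E_j$, and for $F-E_2$ when $r\geq 2$. For generic $J$, two distinct classes with nonzero invariants are represented by distinct simple spheres. Their intersection number is therefore nonnegative.

**The trace.** Write $w_A=\mathrm{GW}(A)\chi(A)T^{\omega(A)}$. For $b,b'\in H^2$, the divisor axiom gives $b*1=b$ and
$$b*b'=(b\cdot b')\,\mathrm{pt}+\sum_{c_1(A)=1}w_A(b\cdot A)(b'\cdot A)\,A+\sum_{c_1(A)=2}w_A(b\cdot A)(b'\cdot A)\,1,$$
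$$b*\mathrm{pt}=\sum_{c_1(A)=2}w_A(b\cdot A)\,A+\sum_{c_1(A)=3}w_A(b\cdot A)\,1.$$
Computing in blocks on $H^0\oplus H^2\oplus H^4$, we obtain
$$\operatorname{tr}((b*)^2)=4\sum_{c_1(A)=2}w_A(b\cdot A)^2+\sum_{c_1(A)=c_1(A')=1}w_Aw_{A'}(b\cdot A)(b\cdot A')(A\cdot A')^2. \tag{3}$$

**Choice of $b$.** For $j\ge3$ we have $2e_j\le e_2+e_3\le2\tau$. Distinguish two cases.

* If $r=1$ or $e_2\le\tau$, put $b=L$, $D_j=E_j$ for $j\ge2$, and $\kappa=e_1-\tau$.
* Otherwise put $b=L-E_2$, $D_2=F-E_2$, $D_j=E_j$ for $j\ge3$, and $\kappa=e_1-e_2\ge0$.

In both cases $b\cdot F=1$, $b\cdot D_j=0$, $\omega(D_j)\le\tau$, and
$$[\omega]-\tau c_1=\kappa F+\sum_{j\ge2}\big(\tau-\omega(D_j)\big)D_j. \tag{4}$$
Define $\eta(A)=A\cdot\big(F+\sum_{j\ge2}D_j\big)$. Then $\eta(F)=0$.

**Claim.** *Suppose $\mathrm{GW}(A)\ne0$, $b\cdot A\ne0$ and $c_1(A)\in\{1,2\}$. Then $\omega(A)\ge\tau c_1(A)$, and $\eta(A)>0$ unless $A=F$.*

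*Proof.* Since $A\neq D_j$, we have $A\cdot D_j\ge0$. Also $A\cdot F\ge0$, so $\eta(A)\ge0$. If $\eta(A)=0$, then $A$ is orthogonal to $F,E_2,\dots,E_r$. It is then an integer multiple of $F$, and its Chern number forces $A=F$.

If $\kappa\ge0$, the area inequality follows from (4). Suppose $\kappa<0$. Then $b=L$, and $\tau-e_j\ge|\kappa|$ for all $j\geq1$. Write $A=dL-\sum m_jE_j$. Since $d\ne0$, the class $A$ differs from every $E_j$, so $m_j\ge0$. The identity $3d=c_1(A)+\sum m_j$ gives $d\ge1$. Therefore
$$\omega(A)-\tau c_1(A)=\kappa d+\sum_{j\ge1}(\tau-e_j)m_j\ \ge\ |\kappa|\Big(\sum m_j-d\Big)=|\kappa|\,(2d-c_1(A))\ge0.\qquad∎$$

**Choice of $\chi$.** For rational $s>0$, set $\chi(A)=(-1)^{L\cdot A}s^{\eta(A)}$. By the Claim, every nonzero term in (3) has $T$-exponent at least $2\tau$. The class $F$ contributes $-4T^{2\tau}$, and every other term carries a positive power of $s$. By Gromov compactness, only finitely many terms have exponent exactly $2\tau$. Hence
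$$\operatorname{tr}((b*)^2)=(-4+O(s))\,T^{2\tau}+\text{higher powers of }T.$$
For small $s$ the lowest-order coefficient is negative, as required.

### 6.3. End of the proof of Theorem 6.1

By [HS, Lemma 1.1], a semipositive manifold satisfies one of the following conditions:

* $\omega=\lambda c_1$ on $\pi_2(M)$, with $\lambda\ge0$;
* $c_1=0$ on $\pi_2(M)$;
* $N\ge n-2$.

Suppose $M$ has a robust hyperbolic pseudo-rotation. By Lemma 3.1, $N=1$ and $n$ is even. So either the first condition holds or $n=2$.

By [BSWX, Theorem 1.6], applied to the point class, a closed manifold with a hyperbolic pseudo-rotation is geometrically uniruled. This means that for every compatible $J$, a nonconstant $J$-holomorphic sphere passes through every point. This excludes $\lambda=0$, and Section 6.1 excludes $\lambda>0$.

Now let $n=2$. For generic $J$, all simple spheres have $c_1\ge1$, and only countably many have $c_1=1$. These cannot cover $M$, so some simple sphere has $c_1\ge2$. By McDuff's theorem [Mc], $M$ is then $\mathbb{CP}^2$, a ruled surface, or a blow-up of one of these. Since $b_1(M)=0$ and $N=1$, it is a blow-up of $\mathbb{CP}^2$ at one or more points. Section 6.2 excludes this. ∎

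## 7. Proof of Theorem B

The next step is usually deduced from the Birkhoff–Lewis–Moser theorem, as in [GG1, Su2]. We include a direct proof, valid on every closed $M$.

**Lemma 7.1.** *If $\phi_H$ has a non-hyperbolic periodic point, then for every $d$ there are $G\in\mathcal H$ arbitrarily close to $H$ with $\phi_G\in\mathcal G_d$.*

*Proof.* Let $x$ be such a point, of minimal period $l$, and put $S=D\phi_H^l(x)$. We can replace $S$ by any nearby symplectic matrix through a $C^\infty$-small change of $H$ that depends smoothly on the matrix. To do so, compose $\phi_H$ with the flow of a small quadratic Hamiltonian centred at $x$ and cut off near $x$.

The matrix $S$ has an invariant real plane on which its determinant is $1$ and its trace lies in $[-2,2]$. For a nonreal eigenvalue on the unit circle, use the real and imaginary parts of an eigenvector. For the eigenvalue $\pm1$, use that its algebraic multiplicity is even. Thus $S\iota=\iota R$ for an injection $\iota:\mathbb R^2\to T_xM$ and some $R\in SL_2(\mathbb R)$ with $|\operatorname{tr}R|\le2$.

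Perturb $\iota$ to an injection $\iota'$ with symplectic image. The nearby injections $S\iota'$ and $\iota'R$ pull $\omega$ back to the same form. By Witt's theorem, the orbits of the symplectic group on injections are the level sets of the submersion $j\mapsto j^*\omega$. So $BS\iota'=\iota'R$ for some symplectic $B$ near the identity. We may therefore assume that $S$ splits symplectically as $R\oplus S'$.

After another perturbation, no eigenvalue of $S'$ is a root of unity, and $R$ is conjugate to the rotation $R_{\theta_0}$ of some finite order $q\ge\max(d,3)$. Choose a family $\phi_\theta$, for $\theta$ near $\theta_0$, with the same periodic orbit and with $D\phi_\theta^l(x)\cong R_\theta\oplus S'$.

As a fixed point of $\phi_\theta^{lq}$, the point $x$ is nondegenerate for $\theta\ne\theta_0$, and its Conley–Zehnder index jumps by $2$ at $\theta_0$. Graded local Floer homology is constant in a family of uniformly isolated fixed points [Gi, Section 3.2]. So $x$ is not uniformly isolated. There are therefore $\theta_j\to\theta_0$ and $y_j\to x$, with $y_j\ne x$, such that $\phi_{\theta_j}^{lq}(y_j)=y_j$.

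For $0<i<q$, the point $x$ is a nondegenerate fixed point of $\phi_{\theta_0}^{li}$. Hence, for large $j$, the point $y_j$ has minimal period $q$ under $\phi_{\theta_j}^l$. Its minimal period under $\phi_{\theta_j}$ is then at least $d$. A final small change of its linearization makes it nondegenerate. ∎

*Proof of Theorem B.* Suppose a nonempty open set $\mathcal U\subset\mathcal H$ contains no $H$ with $\phi_H\in\mathcal G_d$. By Lemma 7.1, every periodic point of every $\phi_H$, $H\in\mathcal U$, is hyperbolic. Such points are nondegenerate, so their minimal periods are less than $d$. They are thus the fixed points of $\phi_H^{d!}$, all isolated, and there are finitely many.

So $\mathcal U$ consists of Hamiltonians generating hyperbolic pseudo-rotations, contradicting Theorem 6.1. Hence $\{H:\phi_H\in\mathcal G_d\}$ is open and dense in $\mathcal H$, and $\mathcal G_d$ is dense in $\mathrm{Ham}$. Every element of the residual set $\bigcap_d\mathcal G_d$ has infinitely many periodic points. ∎

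## 8. Proof of Theorem A

The next proposition adapts the loop-rotation argument of [PS] and [Su1, Lemma 2.1 and Claim 4.1]. It allows non-contractible orbits and requires nondegeneracy at only one orbit.

**Proposition 8.1.** *On every closed $M$, the set $\mathcal G_2$ is disjoint from both the Hofer closure and the $C^0$-closure of $\mathrm{Aut}$.*

*Proof.* Let $x$ be a nondegenerate fixed point of $\phi^k$ with $\phi(x)\ne x$.

*The $C^0$-closure.* Choose a small closed ball $B$ around $x$ that contains no other fixed point of $\phi^k$ and satisfies $\phi(B)\cap B=\emptyset$. If $\psi$ is $C^0$-close to $\phi$, then $\psi(B)\cap B=\emptyset$ and $\psi^k$ has no fixed point on $\partial B$. By degree theory, $\psi^k$ has a fixed point $y\in B$.

If $\psi$ were the time-one map of a flow $\psi^t$, the path $\psi^t(y)$, $0\le t\le1$, would consist of fixed points of $\psi^k$. This path leaves $B$, so it crosses $\partial B$, a contradiction.

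*The Hofer closure.* Fix a Hamiltonian $H^0$ generating $\phi$ and a compatible almost complex structure $J^0$. Choose $c>0$ smaller than both

* the area of every nonconstant $J^0$-holomorphic sphere, and
* the energy of every nontrivial Floer cylinder $\mathbb R\times\mathbb R/k\mathbb Z\to M$ for $(H^0,J^0)$ that is asymptotic at one end to the orbit of $x$.

Such a $c$ exists by compactness and the nondegeneracy of $x$.

If $H$ is another Hamiltonian generating $\phi$, then $g_t=\phi_H^t(\phi_{H^0}^t)^{-1}$ is one-periodic. Put $J_t=(g_t)_*J^0$. The transformation $v\mapsto g_tv$ identifies Floer cylinders and preserves energy. So the same $c$ works for $(H,J)$.

Suppose that $\phi$ is at Hofer distance less than $c/(2k)$ from $\phi_K$, with $K$ autonomous. Write $\|G\|=\int_0^1(\max G_t-\min G_t)\,dt$. Then $\phi=\phi_K\phi_G$ for some $G$ with $\|G\|<c/(2k)$ and $G_t=0$ near $t=0,1$. The Hamiltonian $H_t=K+G_t\circ\phi_K^{-t}$, extended periodically from $[0,1]$, generates $\phi$. Since $K$ is time-independent,
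$$\|H_{\cdot+\rho}-H\|\le2\|H-K\|<c/k\qquad\text{for all }\rho.$$

Let $x(t)=\phi_H^t(x)$. Let $\beta:\mathbb R\to[0,1]$ be smooth and nondecreasing, with $\beta=0$ for $s\le-1$ and $\beta=1$ for $s\ge1$. For $\rho\in[0,1]$, consider the continuation equation on $\mathbb R\times\mathbb R/k\mathbb Z$ with data
$$H^\rho_{s,t}=(1-\beta(s))H_t+\beta(s)H_{t+\rho},\qquad J^\rho_{s,t}=J_{t+\rho\beta(s)} .$$
Let $\mathcal M$ be the space of pairs $(\rho,v)$, where $v$ is a solution from $x(t)$ to $x(t+\rho)$ that is homotopic, relative to its ends, to the map $(s,t)\mapsto x(t+\rho\beta(s))$. For fixed $\rho$ the Fredholm index is zero, by continuity from $\rho=0$.

The reference map has zero symplectic area, and the Hamiltonian integrals at its two ends agree. Moreover, $H_{t+\rho}-H_t$ has mean zero over time and space. The energy identity therefore gives
$$\iint|\partial_sv|^2=\Big|\iint\beta'(s)\,(H_{t+\rho}-H_t)(v)\Big|\le k\,\|H_{\cdot+\rho}-H\|<c .$$

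This bound excludes sphere bubbling. It also excludes breaking: the outermost broken piece would be a nontrivial Floer cylinder asymptotic to $x$, or a time shift of one. Thus $\mathcal M$ is compact.

For $\rho=0$ and $\rho=1$ the energy is zero, so solutions are independent of $s$. At $\rho=0$ there is exactly one solution, and it is regular. At $\rho=1$ there is none, because $x(0)\ne x(1)$.

Now make a small generic perturbation of the Hamiltonian term for $0<\rho<1$ and $|s|\le1$. It preserves the strict energy bound and makes $\mathcal M$ a compact one-manifold with exactly one boundary point. This is impossible. Hence the Hofer distance from $\phi$ to $\mathrm{Aut}$ is at least $c/(2k)$. ∎

*Proof of Theorem A.* By Proposition 8.1, it suffices to show that $\mathcal G_2$ is dense in the stated topologies. For semipositive $M$, this is Theorem B.

Let $M$ be an arbitrary closed symplectic manifold. If $b_1(M)\ne0$, the parity argument of Lemma 3.1, applied to rational Floer homology [FO], excludes hyperbolic pseudo-rotations. Section 7 then gives $C^\infty$-density, as in [GG1].

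If $b_1(M)=0$, then $\mathrm{Ham}$ is $C^1$-open among smooth symplectomorphisms. A generic $C^1$ symplectomorphism has dense periodic points [PR], all of them nondegenerate [Ro]. In particular it has a nondegenerate non-fixed periodic point. This property is $C^1$-open, and smooth symplectomorphisms are $C^1$-dense among $C^1$ ones [Ze]. Hence $\mathcal G_2$ is $C^1$-dense in $\mathrm{Ham}$. ∎

## 9. Beyond the semipositive case

With real coefficients, (F1) and (F2) hold on every closed symplectic manifold [FO, FOOO]. The proof of Proposition 5.1, including the part of Lemma 3.1 that it uses, needs nothing else. So the $C^\infty$ conclusions of Theorems A and B also hold for every closed $M$ on which, for some $\chi:H_2(M;\mathbb Z)\to\mathbb R^\times$, some operator $a*$ has an eigenvalue outside the real Novikov field.

For non-semipositive manifolds that satisfy neither this criterion nor one of those listed in Section 1, we obtain only $C^1$-density.
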